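\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}
\hypersetup{colorlinks=true,allcolors=blue}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\numberwithin{equation}{section}

\newcommand{\p}{\partial}
\newcommand{\db}{\bar{\partial}}
\DeclareMathOperator{\supp}{supp}

\begin{document}
\title[Holomorphic curvature and Bergman kernels]{Negative holomorphic curvature, Bergman kernels, and the canonical bundle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
This note gives a short proof of the Wu--Yau theorem, that a K\"ahler metric of negative holomorphic sectional curvature forces the canonical bundle of a compact manifold to be ample. We solve no nonlinear equation and use no birational geometry. The tools are H\"ormander's $L^2$ estimate on a ball and the Kodaira embedding theorem.
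\end{abstract}

\maketitle

\section{Introduction}

Which curvature conditions make the canonical bundle of a compact complex manifold ample? Negative Ricci curvature does, by Kodaira's embedding theorem. In hyperbolic geometry the natural hypothesis is instead negative holomorphic sectional curvature, and this does not determine the sign of the Ricci curvature at a point. Yau conjectured that for K\"ahler metrics it implies ampleness all the same. Wu and Yau~\cite[Theorem 2]{WY} proved the conjecture for projective manifolds, and Tosatti and Yang~\cite{TY} removed the projectivity assumption. We give a new proof, which covers both cases at once.

\begin{theorem}\label{th:main}
Let $(X,\omega)$ be a compact K\"ahler manifold of dimension $n$. If the holomorphic sectional curvature of $\omega$ is negative at every point, then $K_X$ is ample.
\end{theorem}

Earlier cases are due to Wong--Wu--Yau~\cite{WWY} for Picard number one, and to Heier--Lu--Wong~\cite{HLW} for projective threefolds. The proof in~\cite{WY} obtains nefness from Mori's theory. It then solves a family of Monge--Amp\`ere equations by the Aubin--Yau theorem~\cite{Aubin,Yau}, and controls the solutions by Yau's Schwarz lemma and a lemma of Royden~\cite{Royden}.

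Two shorter proofs followed. Wu and Yau~\cite{WY2} run a continuity method, which avoids Mori's theory but retains the existence theory and higher order estimates for the Monge--Amp\`ere equation. Nomura~\cite{Nomura} uses the maximal existence theorem for the K\"ahler--Ricci flow, together with either higher order estimates or the Demailly--P\u{a}un theorem. Recently OpenAI~\cite{OAI} proved ampleness assuming only that the K\"ahler manifold is hyperbolic (see also \cite{Iwai,Zhang}). That argument combines extremal discs with the Aubin--Yau theorem and birational geometry.

Our proof goes as follows. For a K\"ahler metric $\alpha$, let $S(\alpha)$ be the trace of $\omega$ with respect to $\alpha$. If $S(\alpha)\le 1/t$ with $t$ large, we construct a K\"ahler metric $\alpha'$ in the class $[\alpha]+2\pi c_1(K_X)$ with $S(\alpha')\le 1/(t+c)$, where $c>0$ is fixed. Finitely many such steps make $K_X$ positive. Locally $\alpha'$ is, up to a small patching error, the Bergman metric of a ball weighted by a potential of $\alpha$. Its trace is bounded by the second moment of a peak function, and this moment is estimated by applying H\"ormander's inequality to $n$ explicit polynomials times the peak function. No upper bound for $\alpha$ and no bound for its derivatives is needed, so there is no regularity theory. The Schwarz lemma and Royden's lemma are not needed either.

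Several ingredients are borrowed. The trace $S$ is the quantity estimated in~\cite{WY}, and our iteration is a discrete counterpart of the flow in~\cite{Nomura}. Iterating Bergman kernels of adjoint bundles is an idea of Tsuji~\cite{Tsuji}, who recovers in this way the K\"ahler--Einstein metric when $K_X$ is known to be ample. Berman~\cite{Berman} relates Bergman iterations to the flow. The comparison and patching of local kernels follow Demailly's regularization of currents~\cite{Dem92}. The closest work to our local estimate is that of J.~Liu~\cite[Section 3]{Liu} on the $J$-equation, where H\"ormander's estimate is used to preserve inverse trace bounds under Demailly's regularization. What appears to be new is the cubic term in the test functions~\eqref{eq:F}, which turns negative holomorphic sectional curvature into a strict improvement of the trace bound, and the resulting proof of Theorem~\ref{th:main}.

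The volume form we construct need not be that of a K\"ahler--Einstein metric. Such a metric exists by Theorem~\ref{th:main} and the Aubin--Yau theorem, but it plays no role here.

\subsection*{Notation}
We write $dd^c=\sqrt{-1}\,\p\db$. Volume forms are smooth and positive. If $V$ is a volume form, then $dd^c\log V$, computed from the density of $V$ in any holomorphic chart, is the curvature form of the metric $V^{-1}$ on the canonical bundle. For a positive form $\alpha=\sqrt{-1}\sum\alpha_{i\bar j}\,dz^i\wedge d\bar z^j$ and $\omega=\sqrt{-1}\sum g_{i\bar j}\,dz^i\wedge d\bar z^j$, we put
\[
  S(\alpha)=\sum_{i,j}\alpha^{i\bar j}g_{i\bar j},\qquad
  |\db u|_\alpha^2=\sum_{i,j}\alpha^{i\bar j}\,\overline{u_{\bar i}}\,u_{\bar j}.
\]
Since $S(\alpha)$ is the sum of the reciprocals of the eigenvalues of $\alpha$ relative to $\omega$,
\begin{equation}\label{eq:lower}
  S(\alpha)\le 1/t\quad\Longrightarrow\quad\alpha\ge t\omega.
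\end{equation}
At each point $S$ is a decreasing convex function of $\alpha$, because $\langle A^{-1}e,e\rangle=\max_v\,(2\operatorname{Re}\langle e,v\rangle-\langle Av,v\rangle)$ for a positive Hermitian matrix $A$.

\section{Reduction to a trace estimate}

We first show that it is enough to improve the trace by a fixed amount.

\begin{lemma}\label{le:reduce}
Let $(X,\omega)$ be a compact K\"ahler manifold of dimension $n$. Suppose that there are constants $c,t_0>0$ with the following property: for every $t\ge t_0$ and every K\"ahler metric $\alpha$ with $S(\alpha)\le 1/t$ on $X$, some volume form $V$ satisfies
\begin{equation}\label{eq:step}
  \alpha+dd^c\log V>0,\qquad S(\alpha+dd^c\log V)\le\frac{1}{t+c}\qquad\textup{on $X$}.
\end{equation}
Then $K_X$ is ample.
\end{lemma}

\begin{proof}
The metric $\alpha_0=nt_0\,\omega$ has $S(\alpha_0)=1/t_0$. By induction we find volume forms $V^{(m)}$ and K\"ahler metrics $\alpha_m=\alpha_{m-1}+dd^c\log V^{(m)}$ with $S(\alpha_m)\le 1/(t_0+mc)$. The geometric mean $W=(V^{(1)}\cdots V^{(m)})^{1/m}$ is a volume form, and by~\eqref{eq:lower}
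\[
  m\,dd^c\log W=\alpha_m-\alpha_0\ge(t_0+mc-nt_0)\,\omega.
\]
For large $m$, the metric $W^{-1}$ on $K_X$ therefore has positive curvature. A line bundle on a compact complex manifold that carries such a metric is ample, by Kodaira's theorem~\cite{Kodaira}.
\end{proof}

\section{Proof of the trace estimate}

By compactness, the metric in Theorem~\ref{th:main} satisfies
\begin{equation}\label{eq:H}
  R(\xi,\bar\xi,\xi,\bar\xi)\le-\kappa\,|\xi|_\omega^4\qquad\textup{for all $\xi\in T^{1,0}X$},
\end{equation}
for some constant $\kappa>0$. Thus the next lemma, combined with Lemma~\ref{le:reduce}, proves the theorem.

\begin{lemma}\label{le:step}
If a compact K\"ahler manifold $(X,\omega)$ satisfies~\eqref{eq:H}, then the hypothesis of Lemma~\ref{le:reduce} holds with $c=\kappa/6$ and $t_0$ sufficiently large.
\end{lemma}

We use H\"ormander's estimate~\cite{Hormander} in the following form, due to Demailly~\cite{Dem82} (see also \cite[Theorem 1.1]{Chen}). In the usual statement, $u-h$ is the solution $v$ of $\db v=\db u$.

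\begin{theorem}[H\"ormander]\label{th:L2}
Let $U\subset\mathbb{C}^n$ be a ball, let $\varphi$ be smooth near $\overline U$ with $\alpha=dd^c\varphi>0$, and let $\mu$ be $e^{-\varphi}$ times Lebesgue measure. Let $\psi$ be plurisubharmonic on $U$. For every $u\in C^\infty(U)$ for which the right side below is finite, there is a holomorphic function $h$ on $U$ such that
\[
  \int_U|u-h|^2e^{-\psi}\mu\le\int_U|\db u|_\alpha^2\,e^{-\psi}\mu.
\]
\end{theorem}

Let us fix the local data. Each point $P\in X$ is the center of K\"ahler normal coordinates $z=(z^1,\dots,z^n)$, in which
\begin{equation}\label{eq:normal}
  g_{i\bar j}=\delta_{ij}-E_{ij}+O(|z|^3),\qquad
  E_{ij}=\sum_{k,l}R_{i\bar jk\bar l}(P)\,z^k\bar z^l;
\end{equation}
see \cite[Chapter VI, Theorem 4.8]{DemBook}. They are obtained from a fixed finite atlas by polynomial substitutions of degree at most three, whose coefficients depend continuously on $P$ in each chart. Hence there is an $r>0$ such that they are defined on the geodesic ball $B(P,r)$ for every $P$. We take $r$ so small that on this ball $(g_{i\bar j})\ge I/2$, the expansion~\eqref{eq:normal} holds, and $|z|$ is comparable to the distance from $P$, with constants independent of $P$.

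Cover $X$ by finitely many open sets $U_a$ of diameter less than $r/2$, each a relatively compact Euclidean ball in some chart. The normal coordinates at any $P\in U_a$ are then bounded holomorphic functions on all of $U_a$. Choose real functions $\chi_a\in C_c^\infty(U_a)$ with $\sum_a\chi_a^2=1$. From now on, $C$ denotes a positive constant, which may change from line to line. \emph{Both $C$ and the meaning of ``$t$ large'' depend only on $\omega$, $\kappa$ and these choices, and never on $\alpha$ or $P$; also, $C$ is independent of $t$.}

Given a K\"ahler metric $\alpha$ on $X$, write $\alpha=dd^c\varphi_a$ near $\overline U_a$, and let $\mu_a$ be $e^{-\varphi_a}$ times the Lebesgue measure of the chart. Thus $dd^c\log\mu_a=-\alpha$. Let $\mathcal H_a$ be the Hilbert space of holomorphic functions in $L^2(U_a,\mu_a)$, with norm $\|\cdot\|_a$. Its Bergman kernel on the diagonal is
\[
  B_a(P)=\sum_j|s_j(P)|^2=\max\big\{|s(P)|^2: s\in\mathcal H_a,\ \|s\|_a=1\big\},
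\]
where $\{s_j\}$ is any orthonormal basis. The series converges locally uniformly with all derivatives, and $B_a>0$ because $1\in\mathcal H_a$. On $U_a$ we set
\[
  V_a=B_a\,\mu_a,\qquad \beta_a=\alpha+dd^c\log V_a=dd^c\log B_a.
\]

The first proposition says that $V_a$ solves~\eqref{eq:step} locally, with room to spare. It is the only place where the curvature hypothesis is used.

\begin{prop}\label{pr:local}
Assume~\eqref{eq:H}. If $t$ is large and $S(\alpha)\le 1/t$ on $X$, then
\[
  \beta_a>0\quad\textup{and}\quad S(\beta_a)\le\frac{1}{t+\kappa/5}\qquad\textup{on $U_a$}.
\]
\end{prop}

\begin{proof}
We drop the index $a$. Fix $P\in U$, with normal coordinates $z$. Choose an orthonormal basis $s,s_1,s_2,\dots$ of $\mathcal H$ such that $s_1,s_2,\dots$ is a basis of the hyperplane of functions vanishing at $P$. Then $s(P)\ne0$, and the peak function $s$ is orthogonal to every function in $\mathcal H$ that vanishes at $P$. Consider the probability measure $\nu=|s|^2\mu$ and its second moment
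\[
  M=\int_U|z|^2\,\nu=\sum_i\|z^is\|^2.
\]

For $\xi\in T_P^{1,0}X$, the identity $B=|s|^2\big(1+\sum_{j\ge1}|s_j/s|^2\big)$ gives
\[
  |\xi|_\beta^2=|s(P)|^{-2}\sum_{j\ge1}|\xi s_j|^2.
\]
Expand $z^is$ in the basis $s_1,s_2,\dots$ and differentiate along $\xi$. The Cauchy--Schwarz inequality yields $|\xi^i|^2\le\|z^is\|^2\,|\xi|_\beta^2$. Hence $\beta>0$ at $P$ and
\begin{equation}\label{eq:moment}
  S(\beta)(P)=\sum_i|dz^i|_\beta^2\le M.
\end{equation}

To estimate $M$, we introduce the polynomials
\begin{equation}\label{eq:F}
  F_i=\bar z^i-\frac14\sum_{j,k,l}R_{i\bar jk\bar l}(P)\,\bar z^jz^k\bar z^l,\qquad 1\le i\le n.
\end{equation}
They satisfy two inequalities on $U$:
\begin{equation}\label{eq:two}
  \sum_iz^iF_i\ge|z|^2+\frac\kappa4|z|^4,\qquad
  \sum_i|\db F_i|_\alpha^2\le\frac{1+C|z|^3}{t}.
\end{equation}
The first is~\eqref{eq:H} at $P$, applied to the vector with components $z^i$. For the second, the K\"ahler symmetry $R_{i\bar jk\bar l}=R_{i\bar lk\bar j}$ shows that $(\p F_i/\p\bar z^j)$ is the Hermitian matrix $A=I-E/2$. By~\eqref{eq:normal},
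\[
  A^2=I-E+O(|z|^4)\le(1+C|z|^3)\,(g_{i\bar j}).
\]
Therefore $\sum_i|\db F_i|_\alpha^2=\sum_{k,j}\alpha^{k\bar j}(A^2)_{kj}\le(1+C|z|^3)\,S(\alpha)$, as claimed.

Apply Theorem~\ref{th:L2} with $u=F_is$ and $\psi=0$. We obtain
\[
  F_is=h_i+v_i,\qquad h_i\in\mathcal H,\qquad \|v_i\|^2\le\int_U|\db F_i|_\alpha^2\,\nu.
\]
The function $z^ih_i$ belongs to $\mathcal H$ and vanishes at $P$, so it is orthogonal to $s$. Consequently
\[
  2\int_U\sum_iz^iF_i\,\nu=2\sum_i\int_Uz^iv_i\,\bar s\,\mu\le M+\sum_i\|v_i\|^2.
\]
Inserting~\eqref{eq:two}, we find
\[
  M+\frac\kappa2\int_U|z|^4\,\nu\le\frac1t+\frac Ct\int_U|z|^3\,\nu.
\]
By Young's inequality, the last term is at most $\frac\kappa4\int_U|z|^4\nu+Ct^{-4}$. Since $\int_U|z|^4\nu\ge M^2$, it follows that
\[
  M+\frac\kappa4M^2\le\frac1t+\frac C{t^4}.
\]
The left side increases with $M$, and its value at $M=1/(t+\kappa/5)$ is $t^{-1}+\frac{\kappa}{20}t^{-2}+O(t^{-3})$. Thus $M\le1/(t+\kappa/5)$ for $t$ large, and~\eqref{eq:moment} finishes the proof.
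\end{proof}

Next we check, by the usual cut-off argument, that the local volume forms nearly agree on overlaps.

\begin{prop}\label{pr:compare}
If $\alpha\ge t\omega$ with $t>0$, then $V_a\le e^{C/\sqrt t}\,V_b$ on $\supp\chi_a\cap\supp\chi_b$.
\end{prop}

\begin{proof}
Fix $\rho>0$ such that $2\rho$ is smaller than the injectivity radius of $\omega$ and than the distance from each $\supp\chi_a$ to $X\setminus U_a$. Let $P\in\supp\chi_a\cap\supp\chi_b$, with normal coordinates $z$. The function $\log(\mu_a/\mu_b)$ is pluriharmonic on the simply connected set $B(P,2\rho)\subset U_a\cap U_b$. Hence $\mu_a=|e^f|^2\mu_b$ there, with $f$ holomorphic.

Choose $\theta\in C_c^\infty(B(P,2\rho))$ equal to $1$ on $B(P,\rho)$, with $0\le\theta\le1$ and $|\db\theta|_\omega\le C$. Choose $s\in\mathcal H_a$ with $\|s\|_a=1$ and $|s(P)|^2=B_a(P)$. The function $u=\theta e^fs$, extended by zero to $U_b$, satisfies $\|u\|_b\le1$ and
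\[
  \int_{U_b}|\db u|_\alpha^2\,|z|^{-2n}\mu_b
  =\int_{B(P,2\rho)\setminus B(P,\rho)}|\db\theta|_\alpha^2\,|z|^{-2n}|s|^2\mu_a\le\frac Ct.
\]
Theorem~\ref{th:L2} with $\psi=n\log|z|^2$ gives a holomorphic $h$ on $U_b$ with $\int_{U_b}|u-h|^2|z|^{-2n}\mu_b\le C/t$. As $|z|^{-2n}$ is not integrable near $P$, we have $h(P)=u(P)$. As $|z|\le C$ on $U_b$, we have $\|h\|_b\le1+C/\sqrt t$. Therefore, at $P$,
\[
  V_a=|s|^2\mu_a=|h|^2\mu_b\le\|h\|_b^2\,V_b\le e^{C/\sqrt t}\,V_b.\qedhere
\]
\end{proof}

It remains to patch the $V_a$ together.

\begin{proof}[Proof of Lemma~\ref{le:step}]
Let $t$ be large and let $S(\alpha)\le1/t$, so that $\alpha\ge t\omega$. Put $q=\sqrt t$ and define a volume form on $X$ by
\[
  V=\Big(\sum_a\chi_a^2\,V_a^{\,q}\Big)^{1/q}.
\]
We verify~\eqref{eq:step} at a given point $P$, identifying volume forms with their densities in a chart around $P$. In the sums below, the indices run only over those $a$ with $\chi_a(P)\ne0$. Set
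\[
  y_a=q\log V_a+\log\chi_a^2,\qquad p_a=\frac{e^{y_a}}{\sum_be^{y_b}}.
\]
Near $P$ we have $q\log V\ge\log\sum_ae^{y_a}$, with equality at $P$. This and the convexity of $(y_a)\mapsto\log\sum_ae^{y_a}$ give
\begin{equation}\label{eq:patch}
  q\,dd^c\log V\ge dd^c\log\sum_ae^{y_a}\ge\sum_ap_a\,dd^cy_a\qquad\textup{at $P$}.
\end{equation}
By Proposition~\ref{pr:compare} we have $V_a^{\,q}\le CV_b^{\,q}$ at $P$, and so $p_a\le C\chi_a^2$. Moreover,
\[
  \chi_a^2\,dd^c\log\chi_a^2=2\chi_a\,dd^c\chi_a-2\sqrt{-1}\,\p\chi_a\wedge\db\chi_a\ge-C\omega.
\]
Hence $p_a\,dd^c\log\chi_a^2\ge-C\omega$ at $P$. Writing $\beta=\sum_ap_a\beta_a$, we deduce from~\eqref{eq:patch} that, for $t$ large,
\[
  \alpha+dd^c\log V\ge\beta-\frac{C}{\sqrt t}\,\omega\ge\beta-\frac{\kappa}{30}\,\omega\qquad\textup{at $P$}.
\]
Proposition~\ref{pr:local} and the convexity of $S$ show that $\beta>0$ and $S(\beta)\le1/(t+\kappa/5)$. In particular $\omega\le\beta/(t+\kappa/5)$, by~\eqref{eq:lower}. Thus
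\[
  \alpha+dd^c\log V\ge\frac{t+\kappa/6}{t+\kappa/5}\,\beta>0,
  \qquad\textup{and so}\qquad
  S(\alpha+dd^c\log V)\le\frac1{t+\kappa/6}.
\]
This proves Lemma~\ref{le:step}, and with it Theorem~\ref{th:main}.
\end{proof}

\end{document}
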